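# Every bicomplete ∞-category is presented by a model category, uniquely up to Quillen equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every locally small ∞-category with small limits and colimits is presented by a proper simplicial model category, and that every adjunction between such ∞-categories is presented by a Quillen adjunction. We also prove that model categories with equivalent underlying ∞-categories are Quillen equivalent. Hence every model category is Quillen equivalent to a proper simplicial one. This answers a question of Hovey, for the definition of model category that does not require functorial factorizations. No presentability or cofibrant generation is assumed.

## 1. Introduction

Fix a strongly inaccessible cardinal $\kappa$; *small* means of size less than $\kappa$. All categories and ∞-categories are locally small and have at most $\kappa$ objects up to equivalence. *Bicomplete* means having all small limits and colimits. A *model category* is bicomplete, and its factorizations need not be functorial. We write $M_\infty$ for the ∞-categorical localization of $M$ at its weak equivalences.

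Mazel-Gee [MG1] proved that every Quillen adjunction induces an adjunction of underlying ∞-categories. We determine which ∞-categories, equivalences and adjunctions arise from model categories.

**Theorem A.** *An ∞-category is equivalent to $M_\infty$ for some model category $M$ if and only if it is bicomplete. In that case $M$ can be chosen proper and simplicial.*

**Theorem B.** *For any model categories $M$ and $M'$, every equivalence $M_\infty\simeq M'_\infty$ is induced by a zigzag of Quillen equivalences. In particular, every model category is Quillen equivalent to a proper simplicial model category.*

**Theorem C.** *Every adjunction between bicomplete ∞-categories is equivalent to one induced by a simplicial Quillen adjunction between proper simplicial model categories.*

### Previous results

The "only if" direction of Theorem A is known [DK, BHH]. The converse was known for presentable ∞-categories and their opposites. By work of Simpson, Dugger and Lurie, presentable ∞-categories are exactly those presented by combinatorial model categories, uniquely up to Quillen equivalence [Si; D2; Lu, §A.3.7]. Pavlov [Pa] upgraded this to an equivalence of homotopy theories, which includes the presentable case of Theorem C. Without presentability, Szumiło [Sz] presented cocomplete ∞-categories by cofibration categories, and remarked that his approach does not seem to apply to model categories.

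Hovey asked whether every model category is Quillen equivalent to a simplicial one [Ho, 8.9]. Positive answers were known for:

* combinatorial model categories, and left proper cellular ones [D1, D2];
* left proper cofibrantly generated model categories satisfying a realization axiom [RSS];
* all cofibrantly generated model categories, assuming Vopěnka's principle [Ra].

Theorems A–C remove these hypotheses. Hovey's book includes functorial factorizations in the definition of a model category. Theorem B applies to his model categories, but we do not claim that the model categories we construct have functorial factorizations.

### Method

The key idea of [MG1] is to join a cofibrant half and a fibrant half by "bridge arrows" into one category, the collage. We use the collage for Theorem C, and similar constructions appear in the proofs of Theorems A and B.

* For Theorem A, we turn an arrow $P\to Q$ from a cell complex to a cocell complex into a new object. It receives maps as $P$ does and maps out as $Q$ does.
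* For Theorem B, categories of bridge arrows supply the Quillen equivalences.
* For Theorem C, we apply Theorem A to the collage of the adjunction.

The main difficulty is that a model category has *all* strict limits and colimits, and each must be assigned a homotopy type. We adjoin limits and colimits alternately, in the spirit of Joyal's free bicompletion [Jo]. A separation condition keeps the relevant ones homotopically correct. Our new objects are related to Isbell's envelope [Is], and §5 adapts the gluing of model structures along bifibrations [St].

### Results used

* **(F1)** $M_\infty$ is locally small [DK] and bicomplete [BHH].
* **(F2)** For a simplicial model category $N$, both $N_\infty$ and the simplicial category of bifibrant objects map by equivalences to the localization of the simplicial category $N$ at its weak equivalences [DK, 4.8].
* **(F3)** With levelwise weak equivalences, $(M^{[1]})_\infty\simeq\operatorname{Fun}([1],M_\infty)$ [Ci, 7.9.8].
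* **(F4)** Accessible, accessibly embedded, replete full subcategories are stable under small intersections and under preimages by accessible functors. An accessible functor is $\mu$-accessible and preserves $\mu$-presentable objects for arbitrarily large small regular $\mu$ [AR, 2.37, 2.50, 2.19].

## 2. A strictification theorem

Fix a bicomplete ∞-category $\mathcal C$. We regard a simplicial category $K$ as an ∞-category by applying $\mathrm{Ex}^\infty$ to its hom-objects and taking the coherent nerve. A *map* in $K$ is a vertex of a hom-object. Limits, colimits, monomorphisms and epimorphisms in $K$ are meant in the strict enriched sense.

Let $p:K\to\mathcal C$ be a functor. For maps $i:A\to B$ and $f:U\to V$ in $K$, put
$$\rho(i,f):K(B,U)\longrightarrow \mathrm{Sq}(i,f):=K(A,U)\times_{K(A,V)}K(B,V).$$
Use the same notation in $\mathcal C$, with a homotopy pullback. Given a factorization $pU\to c\to pV$ of $pf$, write $i\pitchfork(f,c)$ if $\rho(i,f)$ is a Kan fibration and
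$$\begin{array}{ccc}K(B,U)&\longrightarrow&\mathrm{Map}(pB,c)\\ \downarrow&&\downarrow\\ \mathrm{Sq}(i,f)&\longrightarrow&\mathrm{Sq}(pi,\,c\to pV)\end{array}\tag{1}$$
is homotopy cartesian. Thus the space of strict fillers of each square is equivalent to the corresponding space of fillers in $\mathcal C$. When $c=pU$ we write $i\pitchfork f$. The relation $(i,c)\pitchfork f$, for a factorization $pA\to c\to pB$, is dual.

**Lemma 2.1.** *(a) The maps $i$ with $i\pitchfork(f,c)$ are closed under retracts, composites, and transfinite composites all of whose colimits are preserved by $p$.*

*(b) If $pi$ or $pf$ is an equivalence, then $i\pitchfork f$ if and only if $\rho(i,f)$ is a trivial Kan fibration.*

*Proof.* (a) Retracts are clear. The map $\rho(i'i,f)$ is the composite of $\rho(i',f)$ and a base change of $\rho(i,f)$. The same holds in $\mathcal C$, so the squares (1) paste. For a transfinite composite, $\rho$ is the limit of a continuous tower of such base changes. It is therefore a Kan fibration whose fibers are the homotopy limits of the fibers in the tower. The fibers in $\mathcal C$ are the corresponding limits.

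(b) The spaces of fillers in $\mathcal C$ are contractible. ∎

For $h:X\to Y$ in $K$, a factorization $h=fi$ *realizes* a factorization $pX\to c\to pY$ of $ph$ if its image under $p$ is equivalent to the latter, relative to $ph$.

**Theorem 2.2.** *There are a simplicial category $N$ with all small weighted limits and colimits, a functor $p:N\to\mathcal C$, and classes of maps $I,F$ closed under retracts, such that:*

1. *$i\pitchfork f$ for all $i\in I$ and $f\in F$;*
2. *for every map $h$, every factorization of $ph$ is realized by some $h=fi$ with $i\in I$ and $f\in F$;*
3. *$p$ preserves the initial and terminal objects, pushouts along $I$, and pullbacks along $F$.*

We prove this in §§3–4. First we deduce two of the main theorems.

**Proof of Theorem A.** Necessity is (F1). Conversely, take $N$ as in Theorem 2.2. Let the cofibrations be $I$, the fibrations $F$, and the weak equivalences the maps inverted by $p$.

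The retract and two-out-of-three axioms are clear. Property (2), with $c=pX$ or $c=pY$, gives the factorizations. Property (1) and Lemma 2.1(b) give the lifting axiom and Quillen's axiom SM7. Property (3) gives properness.

Apply (1) to $0\to A$ and $U\to1$, and (2) to $0\to1$. This shows that $p$ is fully faithful and essentially surjective on the simplicial category of bifibrant objects. By (F2), $p$ induces $N_\infty\simeq\mathcal C$. ∎

**Proof of Theorem C.** Let $\mathcal B\to[1]$ be the collage of an adjunction $\Phi:\mathcal C\rightleftarrows\mathcal D:\Psi$, that is, the associated bicartesian fibration. Then $\mathcal C$ is coreflective in $\mathcal B$, and $\mathcal D$ is reflective.

The colimit in $\mathcal C$ of a diagram in $\mathcal C$ is also a colimit in $\mathcal B$. Any other diagram has cocones only to objects of $\mathcal D$, so its colimit is that of its reflection in $\mathcal D$. With the dual argument, $\mathcal B$ is bicomplete.

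Let $t$ be terminal in $\mathcal C$ and $r$ initial in $\mathcal D$. Then $\mathcal B_{/t}\simeq\mathcal C$ and $\mathcal B_{r/}\simeq\mathcal D$, and $\Phi$ becomes $x\mapsto r\sqcup x$.

Apply Theorem 2.2 to $\mathcal B$, and choose bifibrant objects $T,R$ over $t,r$. There is a simplicial Quillen adjunction of proper simplicial model categories
$$R\sqcup(-):N_{/T}\rightleftarrows N_{R/}:(-)\times T.$$
Mapping spaces between bifibrant objects of these slices are spaces of fillers. So (1), (2) and (F2) show that the slices present $\mathcal B_{/t}$ and $\mathcal B_{r/}$. By (3), the derived left adjoint is $\Phi$, and this determines the adjunction. ∎

## 3. Stages

We build $N$ as an increasing union of small full subcategories.

### 3.1. Presheaves and gluings

For small $K$, let $\widehat K$ be the simplicial category of enriched presheaves, which contains $K$ by Yoneda. Let $p_K:\widehat K\to\mathcal C$ be the left Kan extension of $p$. It is computed by regarding a presheaf as a presheaf of spaces and applying the colimit-preserving extension of $p$. This gives the following properties.

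* **(K1)** $p_K$ preserves pushouts along monomorphisms and filtered colimits, and $p_K(X\times T)\simeq p_KX\otimes T$ for simplicial sets $T$.
* **(K2)** If $K\subset K'\subset\widehat K$ is small and full and $p'=p_K|_{K'}$, then $p'_{K'}X\simeq p_K(X|_K)$.
* **(K3)** If $K$ is the union of a chain of full subcategories $K_\alpha$, then $p_KX\simeq\operatorname{colim}p_{K_\alpha}(X|_{K_\alpha})$.

For (K2) and (K3), both sides preserve colimits of presheaves of spaces and agree on representables. Whenever we extend $p$ up to equivalence along a full inclusion, we choose the extension to restrict to $p$ exactly.

Let $\Sigma$ be a reflective subcategory of a presheaf category, and $\mathcal G$ a class of pointwise monomorphisms between objects of $\Sigma$. A *$\mathcal G$-gluing* is a presheaf $D$ of one of the following two kinds, with colimits computed pointwise.

* **Attachment.** Let $g:X\to X'$ lie in $\mathcal G$, and let $m:T\to T'$ be an inclusion of finite simplicial sets. Then $D$ is the pushout of the pushout-product
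$$g\,\square\,m:(X\times T')\cup(X'\times T)\longrightarrow X'\times T'$$
along a map to some $Y\in\Sigma$. Its *leg* is $Y\to D$.
* **Chain.** $D=\operatorname{colim}_{\alpha<\lambda}X_\alpha$, where $\lambda>0$ is a small ordinal and all maps $X_\alpha\to X_\beta$ lie in $\mathcal G$. Its *legs* are the maps $X_\alpha\to D$.

By (K1), the Kan extension of $p$ takes a gluing to the corresponding colimit in $\mathcal C$.

### 3.2. The definition

A *stage* is a small simplicial category $K$ with a functor $p:K\to\mathcal C$ and the following data.

**Marked maps.** A set of *marked monomorphisms* and a set of *marked epimorphisms*. We require $\rho(e,i)$ to be an isomorphism whenever $e$ is a marked epimorphism and $i$ is a marked monomorphism.

**Lifting classes.** A set $I$ of marked monomorphisms and a set $F$ of marked epimorphisms, with $i\pitchfork f$ for all $i\in I$ and $f\in F$.

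**A colimit system $(S,\Gamma,\mathcal G)$.** Here $S\subset K$ is a full subcategory. The small set $\Gamma$ consists of conical colimit cones and tensors by finite simplicial sets, lying in $S$ and having their universal property in $K$. It includes a colimit for every finite diagram in $S$, and a tensor of every object of $S$ with every finite simplicial set.

Let $\mathrm{Mod}(S)\subset\widehat S$ consist of the presheaves taking $\Gamma$ to limits. It is locally presentable and reflective, with reflector $a$. Then $\mathcal G$ is a class of maps in $\mathrm{Mod}(S)$ satisfying:

* **(G1)** $\mathcal G$ contains the isomorphisms, is closed under composition, and spans an accessible, accessibly embedded subcategory of the ordinary arrow category.
* **(G2)** $\mathcal G$ lies in the closure, under pointwise filtered colimits of arrows, of the marked monomorphisms in $S$.
* **(G3)** For every $\mathcal G$-gluing $D$, the functor $p_S$ inverts $D\to aD$. The composite of each leg with $D\to aD$ lies in $\mathcal G$.
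* **(G4)** Each marked monomorphism either lies in $S$ and belongs to $\mathcal G$, or restricts to an isomorphism of presheaves on $S$.

**A limit system.** This is a colimit system for $K^{\mathrm{op}}\to\mathcal C^{\mathrm{op}}$, using the marked epimorphisms.

An *extension* of a stage is a stage in which $K\subset K'$ is full, $p'$ extends $p$, and $I,F,S,\Gamma$ and the sets of marked maps are contained in their counterparts. We also require:

* **(E)** Restriction $r:\widehat{S'}\to\widehat S$ takes $\mathcal G'$ into $\mathcal G$, and $arD\to ra'D$ is an isomorphism for every $\mathcal G'$-gluing $D$.

The same conditions are imposed on the limit systems. Extension is transitive, and all these definitions are self-dual.

We will use the following observation.

**Flatness.** *Every $x\in\mathrm{Mod}(S)$ is the pointwise colimit of the representables mapping to it, and this colimit is filtered.*

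Indeed, the ordinary category of maps $s\to x$ has finite colimits. The colimit formula holds in simplicial degree $0$ by density, and then in degree $n$ because $x(s)_n=x(s\otimes\Delta^n)_0$.

**Lemma 3.1.** *Every nonempty small chain of stages has a common extension whose category, subcategories and sets of maps are the unions of those in the chain.*

*Proof.* Take unions of all the small data. Let $\mathcal G$ consist of the maps whose restriction to every $S_\alpha$ lies in $\mathcal G_\alpha$. Then (G1) follows from (F4). Every map in $\widehat S$ is the filtered colimit of the left Kan extensions of its restrictions to the $S_\alpha$, which gives (G2).

Let $D$ be a gluing, with restrictions $D_\alpha$. By (E), the presheaves $a_\alpha D_\alpha$ are compatible under restriction. They assemble to an object of $\mathrm{Mod}(S)$ with the universal property of $aD$. This proves (E), and (G3) follows using (K3).

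A marked monomorphism restricts to a map of $\mathcal G_\alpha$ for all large $\alpha$ by (G4), hence for all $\alpha$ by (E). If it lies in $S$, it therefore belongs to $\mathcal G$. Otherwise these restrictions are all isomorphisms. This proves (G4). The limit system is dual. ∎

### 3.3. Adjoining colimits

Fix a stage. Call $X\in\widehat K$ *separated* if it takes marked epimorphisms to monomorphisms. Call a map $X\to X'$ *closed* if it is a monomorphism and
$$X(V)=X(U)\times_{X'(U)}X'(V)$$
for each marked epimorphism $U\to V$. Equivalently, restriction along marked epimorphisms preserves the degreewise complement $X'\smallsetminus X$.

The description by complements gives three facts.

* Closed maps are stable under pushouts, composites, filtered colimits of arrows, and pushout-products with inclusions of simplicial sets.
* If $X\to X'$ is closed and $X',Y$ are separated, then any pushout $Y\cup_XX'$ is separated.
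* Separated presheaves are stable under filtered colimits and products with simplicial sets.

By the axioms on marked maps, representables are separated and marked monomorphisms are closed.

Let $r:\widehat K\to\widehat S$ be restriction and $L$ its left adjoint, so that $rL\cong\mathrm{id}$. Put
$$\Sigma=\{X\in\widehat K: X\text{ is separated and }rX\in\mathrm{Mod}(S)\}.$$
This is a reflective, locally presentable simplicial subcategory containing $K$.

For $x\in\mathrm{Mod}(S)$, flatness shows that $Lx\in\Sigma$ and that the canonical map $p_Sx\to p_KLx$ is an equivalence. By (G2), $L$ takes maps in $\mathcal G$ to closed maps.

Define $\mathcal G'$ to consist of the maps $g:X\to X'$ in $\Sigma$ such that $rg\in\mathcal G$ and
$$\bar g:X\cup_{LrX}LrX'\longrightarrow X'$$
is closed. Every such $g$ is closed. By (G4), $\mathcal G'$ contains the marked monomorphisms.

The class $\mathcal G'$ satisfies (G1). It is closed under composition because $\overline{g'g}$ is the composite of a pushout of $\bar g$ with $\bar g'$. It is accessible by (F4), applied to $g\mapsto(rg,\bar g)$.

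**Lemma 3.2.** *Let $D$ be a $\mathcal G'$-gluing and $D\to E$ its reflection in $\Sigma$. Then $rE=arD$, the functor $p_K$ inverts $D\to E$, and the composite of each leg with $D\to E$ lies in $\mathcal G'$.*

*Proof.* The presheaf $d=rD$ is a $\mathcal G$-gluing. We will show that the reflection is
$$E:=D\cup_{Ld}Lad.$$
Certainly $rE=ad$, and $D\to E$ induces an isomorphism on maps into any object of $\Sigma$.

For a leg $Y\to D$, put $\bar Y=Y\cup_{LrY}Lad$. By (G3), $rY\to ad$ lies in $\mathcal G$, so $\bar Y$ is separated. It remains to prove that $E$ is separated, that each $\bar Y\to E$ is closed, and that $p_K$ inverts $D\to E$.

The map $p_Sd\to p_KLd$ is an equivalence, since (K1) computes both sides as the same colimit. Hence, by (G3), $p_K$ inverts $Ld\to Lad$.

*Attachments.* Put $Y_1=Y\cup_{LrY}Ld$. This is the result of attaching $Lrg\,\square\,m$ to $Y$. Since $g$ is a pushout of $Lrg$ followed by $\bar g$, the map $Y_1\to D$ is a pushout of $\bar g\,\square\,m$. So is $\bar Y\to E$, because $E=D\cup_{Y_1}\bar Y$. As $\bar g\,\square\,m$ is closed with separated target, $\bar Y\to E$ is closed and $E$ is separated.

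Both $LrY\to Ld$ and $LrY\to Lad$ are monomorphisms, so $p_K$ inverts $Y_1\to\bar Y$ by (K1). Since $Y_1\to D$ is a monomorphism, $p_K$ also inverts $D\to E$.

*Chains.* Here $E=\operatorname{colim}\bar X_\alpha$, which is separated. If $g:X_\alpha\to X_\beta$ is a transition map, then $\bar X_\alpha\to\bar X_\beta$ is a pushout of $\bar g$. Hence $\bar X_\alpha\to E$ is closed. Finally,
$$p_KE\simeq\operatorname*{colim}_\alpha\bigl(p_KX_\alpha\sqcup_{p_KLrX_\alpha}p_KLad\bigr)\simeq p_KD\sqcup_{p_KLd}p_KLad\simeq p_KD.\qquad∎$$

**Lemma 3.3.** *For arbitrarily large small regular $\mu$, there is an extension with the following properties.*

* *$K'=S'$ is a small version of the category of $\mu$-presentable objects of $\Sigma$, and $p'=p_K|_{K'}$.*
* *$\Gamma'$ contains a colimit of every $\mu$-small diagram in $K'$.*
* *The marked monomorphisms are the maps of $\mathcal G'$ in $K'$.*
* *The marked epimorphisms, the limit system, $I$ and $F$ are unchanged.*

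*Proof.* Choose $\mu$ larger than the sizes of the diagrams in $\Gamma$, and so that $\Sigma$ is closed under $\mu$-filtered colimits in $\widehat K$. By (F4), we may also arrange that each map in $\mathcal G'$ is a $\mu$-filtered colimit of maps in $\mathcal G'$ between $\mu$-presentable objects.

The inclusion $K\subset K'$ preserves all existing limits and the colimits in $\Gamma$. Marked epimorphisms remain epimorphisms because the objects of $K'$ are separated. The new marked monomorphisms are closed, which gives the condition on $\rho(e,i)$. The limit system is unaffected.

Let $\Gamma'$ consist of the $\mu$-small conical colimits and finite tensors in $K'$. Restriction to $K$ identifies $\mathrm{Mod}(S')$ with $\Sigma$, by the usual description of a locally presentable enriched category [Ke]. Under this identification, $\mathcal G'$ satisfies (G1). It satisfies (G2) by the choice of $\mu$, and (G4) by definition. Lemma 3.2 and (K2) give (G3) and (E). ∎

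In particular, any given object of $\Sigma$ can be adjoined to the stage. After this extension, the marked monomorphisms are closed under composition.

### 3.4. Turning an arrow into an object

**Lemma 3.4.** *Let $u:P\to Q$ be a map in a stage $K$. There is an extension $K^+$ with one new object $Z$ and a factorization*
$$P\xrightarrow{\,i\,}Z\xrightarrow{\,f\,}Q$$
*of $u$ into a marked monomorphism and a marked epimorphism, inducing isomorphisms*
$$K(k,P)\cong K^+(k,Z),\qquad K(Q,k)\cong K^+(Z,k)\qquad(k\in K).\tag{2}$$
*The sets $I,F$ are unchanged. We can arrange either one of the following.*

*(a) The factorization realizes a prescribed factorization $pP\to c\to pQ$ of $pu$.*

*(b) The map $pi$ is an equivalence, and the map $K^+(Z,Z)\to\mathrm{Sq}(u,u)$ induced by (2) is a trivial Kan fibration.*

*Proof.* Put $J=K(Q,P)$ and $E=\mathrm{Sq}(u,u)$. Thus $E$ is the simplicial monoid of pairs $(\phi,\psi)$ with $u\phi=\psi u$. It acts on both sides of $J$, by $(\phi,\psi)j=\phi j$ and $j(\phi,\psi)=j\psi$. Define $\partial:J\to E$ by $\partial j=(ju,uj)$.

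Suppose $\partial$ factors as $J\hookrightarrow R\to E$, where $R\to E$ is a map of simplicial monoids and $J$ is a two-sided ideal on which $R$ acts through $E$. Define $K^+$ by (2) and $K^+(Z,Z)=R$, with these composition rules:

* a composite $k\to Z\to k'$ is formed by inserting $u$;
* a composite $Z\to k\to Z$ is the composite $Q\to k\to P$ in $J$;
* $R$ acts on the hom-objects (2) through $\phi$ and $\psi$.

Associativity follows from $u\phi=\psi u$ and the assumptions on $R$. Let $i$ and $f$ correspond to $\mathrm{id}_P$ and $\mathrm{id}_Q$.

We claim that any extension of $p$ to $K^+$ gives an extension of stages, on marking $i$ and $f$. By (2), the inclusion of $K$ preserves limits, colimits, monomorphisms and epimorphisms. Both $K^+(Z,i)$ and $K^+(f,Z)$ are the inclusion $J\subset R$. So $i$ is a monomorphism and $f$ is an epimorphism.

Moreover, $\rho(f,i)$ is the isomorphism $J\to J\times_RJ$. The other new instances of the condition on marked maps follow from (2). So do (G4) for $i$ and its dual for $f$. We keep the old colimit and limit systems, and the claim follows.

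(a) Take $R=\{1\}\sqcup J$. To extend $p$, form the collage $H$ of $u:[1]\to K$. It is obtained from $K$ by adjoining an arrow $v_0\to v_1$, with
$$H(v_0,k)=K(P,k),\qquad H(v_1,k)=K(Q,k),\qquad H(k,v_0)=H(k,v_1)=\varnothing.$$
As an ∞-category, $H$ is the cocartesian fibration over $[1]$ classified by $u:[1]\to K$. It is therefore the mapping cylinder of this functor [Lu, §3.2.2]. So the transformation from $(pP\to c)$ to $(pP\to pQ)$ extends $p$ to $H$.

In $\widehat H$, put $Z=P\cup_{v_0}v_1$. Then
$$Z(k)=K(k,P),\qquad Z(v_0)=K(P,P),\qquad Z(v_1)=\{1\}\sqcup J.$$
It follows that the full subcategory on $K$ and $Z$ is $K^+$. Since $v_0\to v_1$ is a monomorphism of presheaves, $p_HZ\simeq pP\sqcup_{pP}c\simeq c$. Use the restriction of $p_H$.

(b) Take $R$ to be the partial map classifier of $J$ over $E$. Its $n$-simplices are triples $(e,T,j)$, where $e\in E_n$, $T\subset\Delta^n$ is a subcomplex, and $j:T\to J$ satisfies $\partial j=e|_T$. Multiply by
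$$(e,T,j)(e',T',j')=(ee',\;T\cup T',\;je'\cup ej').$$
This is well defined because $je'=juj'=ej'$ on $T\cap T'$. It is associative, with unit $(1,\varnothing,\varnothing)$. The triples with $T=\Delta^n$ form the required ideal $J$.

The map $R\to E$ is a trivial Kan fibration. Indeed, a lift over $\partial\Delta^n$ is a pair $(T,j)$ with $T\subset\partial\Delta^n$, and the same pair defines a lift over $\Delta^n$. Extend $p$ by composing with the retraction $K^+\to K$ that sends $Z$ to $P$, $i$ to the identity, and $f$ to $u$. ∎

## 4. Realizing factorizations

We first need a small object argument relative to $p$.

**Lemma 4.1.** *Let $h:X\to Y$ be a map in a stage, and $pX\to c\to pY$ a factorization of $ph$. There is an extension, with the same $I$ and $F$, containing a factorization $X\xrightarrow{j}P\xrightarrow{g}Y$ of $h$ with $j$ a marked monomorphism. It comes with a map $\eta:pP\to c$ under $pX$ and over $pY$, such that:*

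*(a) $i\pitchfork(g,c)$ for all $i\in I\cup\{j\}$;*

*(b) $j\pitchfork f$ for all $f\in F$;*

*(c) $\eta$ is an equivalence if the original stage satisfies $S=K$ and the following condition.*

> *(†) For every map $k\to Y$ in $K$ and every map $pk\to c$ over $pY$, the resulting factorization is realized in $K$ with first map in $I$.*

*Proof.* Work in $\Sigma$, with the functor $p_K$. We build a continuous chain $X=P_0\to P_1\to\cdots$ over $Y$, with compatible maps $\eta_\alpha:p_KP_\alpha\to c$ over $pY$. Each successor step is an attachment followed by reflection into $\Sigma$. It solves a problem of one of two kinds, for some $i\in I$.

*First kind.* The problem is a lifting problem of a horn inclusion $m$ against $\rho(i,P_\alpha\to Y)$. Attach $i\,\square\,m$. By Lemma 3.2 and (K1), $p_KP_\alpha\to p_KP_{\alpha+1}$ is an equivalence, so $\eta_\alpha$ extends.

*Second kind.* The problem consists of:

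* a square $s$ from $i$ to $P_\alpha\to Y$;
* a map from $\partial\Delta^n$ to the space of strict fillers of $s$;
* an extension to $\Delta^n$ of the induced map to the space of fillers from $pi$ to $c\to pY$.

Attach $i\,\square\,(\partial\Delta^n\subset\Delta^n)$, using $s$ constantly in the $\Delta^n$ direction. By Lemma 3.2 and (K1), $p_KP_{\alpha+1}$ is the corresponding pushout over $pY$. The given extension therefore defines $\eta_{\alpha+1}$, and the new simplex of strict fillers maps to that extension.

By induction and Lemma 3.2, all maps $P_\alpha\to P_\beta$ lie in $\mathcal G'$, and $p_K$ preserves the colimits at limit steps. So $\eta$ extends at those steps too.

There is a small set of problems at each point, taking extensions up to homotopy. Choose a small regular $\nu$ such that $\nu$-filtered colimits in $\Sigma$ are pointwise. Perform $\nu$ rounds, each solving all the problems present at its start, and call the result $P$.

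Every problem for $P$ comes from an earlier round. So for $i\in I$, the map $\rho(i,g)$ is a Kan fibration, and (1) induces equivalences on fibers. Thus $i\pitchfork(g,c)$.

Next suppose that $i\pitchfork(f,c')$, and that $P_\alpha\to P_{\alpha+1}$ attaches $i\,\square\,m$ for some $m:T\to T'$. Then $\rho(P_\alpha\to P_{\alpha+1},f)$ is a base change of the pullback-power of $\rho(i,f)$ by $m$, hence a Kan fibration. Each fiber is a space of sections of $\rho(i,f)$ over $T'$ extending a given section over $T$. By Lemma 3.2 and (K1), the corresponding fiber in $\mathcal C$ has the same description in terms of the right-hand map of (1). As (1) is homotopy cartesian, we conclude that
$$(P_\alpha\to P_{\alpha+1})\pitchfork(f,c').$$
Lemma 2.1(a) now gives $j\pitchfork(g,c)$ and (b). Adjoin $P$ to the stage by Lemma 3.3.

For (c), flatness gives $p_KP\simeq\operatorname{colim}_{k\to P}pk$, indexed by a filtered category. Given $k\to P$, apply (†) to $pk\to p_KP\to c$. We obtain $k\to k'$ in $I$, over $Y$, and an equivalence $pk'\simeq c$ under $pk$ and over $pY$. By (a), this equivalence is induced by an extension $k'\to P$ of $k\to P$.

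The objects $k'\to P$ for which $pk'\to c$ is an equivalence therefore form a cofinal filtered subcategory. Hence $\eta$ is an equivalence. ∎

**Proposition 4.2.** *Let $h:X\to Y$ be a map in a stage. Every factorization $pX\to c\to pY$ of $ph$ is realized, in some extension, by a map in $I$ followed by a map in $F$.*

*Proof.* **Step 1: we can put the first map in $I$.** The dual of Lemma 4.1 gives $X\xrightarrow{u}Q\to Y$ and $c\to pQ$, with $(u,c)\pitchfork f'$ for all $f'\in F$. Apply Lemma 3.4(a) to $pX\to c\to pQ$. By (2), the resulting marked monomorphism $i:X\to Z$ satisfies $i\pitchfork f'$ for all $f'\in F$. So we may add it to $I$.

**Step 2: a cell complex.** Apply Step 1 to each of the small set of factorizations occurring in (†), and then apply Lemma 3.3. Repeat this $\omega$ times, taking unions by Lemma 3.1. The resulting stage satisfies $S=K$ and (†).

Keep $I$ and $F$ fixed from now until the last line of the proof. Lemma 4.1 gives a factorization $X\xrightarrow{j}P\xrightarrow{g}Y$ realizing the given one, with $j$ marked and
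$$i'\pitchfork g\quad(i'\in I),\qquad j\pitchfork g,\qquad j\pitchfork f'\quad(f'\in F).$$
We cannot add $g$ to $F$, because it need not be a marked epimorphism.

**Step 3: a cocell complex.** Apply the dual of Lemma 4.1 to $g$ and the factorization $pP=pP\to pY$. We get $P\xrightarrow{u}Q\xrightarrow{q}Y$, with $q$ a marked epimorphism. The relevant spaces of fillers in $\mathcal C$ are contractible, so
$$\rho(u,f')\text{ is a trivial Kan fibration for all }f'\in F\cup\{q\}.\tag{3}$$

**Step 4: the bridge.** Apply Lemma 3.4(b) to $u$, obtaining
$$X\xrightarrow{\,j\,}P\xrightarrow{\,i\,}Z\xrightarrow{\,f\,}Q\xrightarrow{\,q\,}Y.$$
Since $pi$ is an equivalence, $h=(qf)(ij)$ realizes the given factorization. We check three lifting relations.

First, let $i'\in I\cup\{j\}$. By (2), $\rho(i',qf)\cong\rho(i',g)$, compatibly with the squares (1). Hence $i'\pitchfork qf$.

Second, let $f'\in F$. By (2), $\rho(i,f')\cong\rho(u,f')$. So $i\pitchfork f'$ by (3) and Lemma 2.1(b), and hence $ij\pitchfork f'$.

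Third, $\rho(i,qf)$ is the composite
$$K^+(Z,Z)\longrightarrow\mathrm{Sq}(u,u)\longrightarrow K(P,P)\times_{K(P,Y)}K(Q,Y).$$
The first map is a trivial Kan fibration by Lemma 3.4(b). The second is a base change of $\rho(u,q)$, so it is one by (3). Thus $i\pitchfork qf$. Together with $j\pitchfork qf$, this gives $ij\pitchfork qf$.

After applying Lemma 3.3 and its dual, both $ij$ and $qf$ are marked. Add $ij$ to $I$ and $qf$ to $F$. ∎

**Proof of Theorem 2.2.** Start with $K=\{0\to1\}$, where $p0$ is initial and $p1$ is terminal. Mark only the identities, and let $I=F=\varnothing$. Take the colimit system on $\{0\}$ and the limit system on $\{1\}$, with $\mathcal G$ the isomorphisms in each case. This is a stage.

Build a chain of extensions of length $\kappa$, using Lemma 3.1 at limit ordinals. Each stage gives at most $\kappa$ pairs consisting of a map $h$ and an equivalence class of factorizations of $ph$. Since $\kappa\cdot\kappa=\kappa$, we can arrange two things:

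* Proposition 4.2 is eventually applied to every such pair;
* Lemma 3.3 and its dual are each applied cofinally often, with $\mu$ tending to $\kappa$.

Let $N$ be the union. It is locally small because the inclusions are full.

Every small diagram lies in some stage, and acquires a colimit in $\Gamma$ at a later stage. This remains a colimit at all subsequent stages, hence in $N$. The same holds for finite tensors, and dually. So $N$ has all small weighted limits and colimits.

Let $I$ and $F$ be the retract closures of the unions of the lifting classes. Properties (1) and (2) hold by construction. The objects $0$ and $1$ remain initial and terminal.

By Lemma 3.2 with $m:\varnothing\to\Delta^0$, the functor $p$ preserves pushouts along marked monomorphisms. A pushout square along a retract of such a map is a retract of a pushout square along the map itself. So $p$ preserves pushouts along $I$. The statement for pullbacks is dual. ∎

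## 5. Uniqueness up to Quillen equivalence

In this section we forget enrichments, so that $N$ denotes an ordinary category.

Following [MG2], a *model structure* on an ∞-category consists of three classes of maps satisfying the usual retract, two-out-of-three, lifting and factorization axioms. Here lifting means that the space of fillers is nonempty. As usual, cofibrations and trivial cofibrations are characterized by lifting, so they are stable under pushout.

### 5.1. Pulling back model structures

A *lifting structure* on a functor $q:\mathcal A\to\mathcal B$ of ∞-categories is a pair $(I,F)$ of retract-closed classes in $\mathcal A$ with two properties.

* For every square from a map in $I$ to a map in $F$, every filler of its image comes, up to homotopy, from a filler in $\mathcal A$.
* For every map $h$, every factorization of $qh$ is realized by a map in $I$ followed by a map in $F$.

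Theorem 2.2 gives a lifting structure on $N\to\mathcal C$. A cartesian fibration has the lifting structure (all maps, cartesian maps). Dually, a cocartesian fibration has the lifting structure (cocartesian maps, all maps).

Both properties say that certain maps of spaces are surjective on components. So lifting structures are stable under base change. They also compose: on $q'q$, take $I_q\cap q^{-1}I_{q'}$ and $F_q\cap q^{-1}F_{q'}$.

Given a lifting structure on $q$, any model structure $(W,\mathrm{Cof},\mathrm{Fib})$ on $\mathcal B$ *pulls back* to the model structure
$$\bigl(q^{-1}W,\;I\cap q^{-1}\mathrm{Cof},\;F\cap q^{-1}\mathrm{Fib}\bigr)$$
on $\mathcal A$. To find a filler or a factorization, first find it in $\mathcal B$ and then lift it.

Let $\mathcal D$ be a bicomplete ∞-category with a model structure. Choose $q:N_{\mathcal D}\to\mathcal D$ by Theorem 2.2, and give $N_{\mathcal D}$ the pulled-back model structure.

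For a model category $M$, call an adjunction $L:M\rightleftarrows\mathcal D:\pi$ a *comparison* if:

* $L$ preserves cofibrations;
* $L$ preserves and reflects weak equivalences;
* the counit is a weak equivalence at fibrant objects.

**Lemma 5.1.** *A comparison gives left Quillen equivalences $M\leftarrow P\to N_{\mathcal D}$. For cofibrant objects of $P$, with images $m$ and $X$, there is a natural equivalence $Lm\simeq qX$.*

*Proof.* The composite $\Phi=\pi q$ is a functor of ordinary categories. Let $P$ be the category of bridge arrows $(m,X,m\to\Phi X)$. Its colimits are computed componentwise. The limit of a diagram $(m_j,X_j)$ has components $X=\lim X_j$ and
$$m=\lim m_j\times_{\lim\Phi X_j}\Phi X.$$
So $P$ is bicomplete.

We have $P\simeq(L\downarrow\mathcal D)\times_{\mathcal D}N_{\mathcal D}$. The projection $P\to M$ is therefore a base change of $q$ followed by the cocartesian fibration $(L\downarrow\mathcal D)\to M$. Pull back the model structure of $M$ along it.

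A map $(m,X)\to(m',X')$ is then a cofibration exactly when $m\to m'$ is a cofibration, $X\to X'$ lies in $I$, and the canonical map
$$qX\sqcup_{Lm}Lm'\longrightarrow qX'$$
is an equivalence. In particular, $Lm\simeq qX$ for cofibrant $(m,X)$.

This description shows that both projections preserve cofibrations and trivial cofibrations. It also shows that both reflect weak equivalences between cofibrant objects. Their right adjoints are $m\mapsto(m,1)$ and $X\mapsto(\Phi X,X)$. It remains to check that the derived counits at fibrant objects are weak equivalences.

For $P\to M$, the counit is invertible and the functor preserves all weak equivalences. For $P\to N_{\mathcal D}$, let $X$ be fibrant, and let $(m',X')\to(\Phi X,X)$ be a cofibrant replacement. Then $qX'\to qX$ is the composite
$$qX'\simeq Lm'\longrightarrow L\pi qX\longrightarrow qX.$$
Both arrows are weak equivalences, the second because $qX$ is fibrant. ∎

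### 5.2. Constructing comparisons

Let $M$ be any model category, with localization $\gamma:M\to\mathcal C=M_\infty$.

**Lemma 5.2.** *There are a bicomplete ∞-category $\mathcal E$ and adjunctions*
$$L:M\rightleftarrows\mathcal E:\pi,\qquad\lambda:\mathcal C\rightleftarrows\mathcal E:u,$$
*with $uL\simeq\gamma$, $u\lambda\simeq\mathrm{id}$ and $\pi\lambda\simeq0$. Moreover, $\mathcal E$ has a model structure whose weak equivalences are the maps inverted by $u$, and whose cofibrations are the maps sent to cofibrations by $\pi$. For this structure, $L\dashv\pi$ is a comparison.*

*Proof.* Give the arrow category $A=M^{[1]}$ an auxiliary model structure. A map $(m\to z)\to(m'\to z')$ is:

* a weak equivalence if $m\to m'$ is an isomorphism and $z\to z'$ is a weak equivalence;
* a fibration if $z\to z'$ is a fibration;
* a cofibration if $z\sqcup_mm'\to z'$ is a cofibration.

The two factorizations come from factoring $z\to z'$ and $z\sqcup_mm'\to z'$. Each required lifting problem has an isomorphism among its source components, so it reduces to one in $M$.

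Put $\mathcal E=A_\infty$, which is bicomplete by (F1). The source and target functors induce $\pi$ and $u$. Their left adjoints $m\mapsto(m=m)$ and $z\mapsto(0\to z)$ induce $L$ and $\lambda$. The units and counits descend to the localizations, giving the stated adjunctions and identities.

Define weak equivalences and cofibrations in $\mathcal E$ as in the statement. Define fibrations by the right lifting property against trivial cofibrations. The retract and two-out-of-three axioms are clear.

Every cofibration of $\mathcal E$ is represented by a cofibration
$$i:(a\to y)\longrightarrow(b\to y')$$
between cofibrant objects of $A$, where $a\to b$ is a cofibration of $M$. Then $y\to y'$ is also a cofibration. It is trivial if the original map is a weak equivalence.

By (F3), every square in $\mathcal E$ from $i$ to a map between fibrant objects of $A$ comes from a strict square. Indeed, these two maps are respectively cofibrant and fibrant in the projective structure on $A^{[1]}$. So strict lifting in $A$ suffices to prove lifting in $\mathcal E$.

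Now represent an arbitrary map of $\mathcal E$ by $(m\to z)\to(m'\to z')$, with $z\to z'$ a fibration between fibrant objects. We factor it in two ways.

*First,* factor $m\to m''\to m'$ as a cofibration followed by a trivial fibration. This gives
$$(m\to z)\longrightarrow(m''\to z')\longrightarrow(m'\to z').\tag{4}$$
The first map is a cofibration of $\mathcal E$. The second is a weak equivalence with the right lifting property against every $i$ as above.

*Second,* factor $m\to m''\to m'\times_{z'}z$ in the same way. This gives
$$(m\to z)\longrightarrow(m''\to z)\longrightarrow(m'\to z').\tag{5}$$
The first map is a trivial cofibration of $\mathcal E$. The second is a fibration: when $y\to y'$ is trivial, first lift $y'\to z$ and then lift $b\to m''$.

By two-out-of-three and the retract argument, every trivial fibration is a retract of the second map in its factorization (4). So it lifts against all cofibrations. This completes the model axioms.

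The functor $L$ preserves cofibrations. It preserves and reflects weak equivalences because $uL\simeq\gamma$. By (5) with terminal target, every fibrant object is a retract of some $(m''\to z)$ for which $m''\to z$ is a weak equivalence. The counit at such an object is inverted by $u$. So $L\dashv\pi$ is a comparison. ∎

**Proof of Theorem B.** Let $p:N\to\mathcal C=M_\infty$ be given by Theorem 2.2, with the proper simplicial model structure of Theorem A. Let $\mathcal D$ be the ∞-category of triples
$$(n\in N,\;e\in\mathcal E,\;pn\to ue).$$
Equivalently, the third entry is a map $\lambda pn\to e$. Limits in $\mathcal D$ are componentwise. The colimit of a diagram $(n_j,e_j)$ has components $n=\operatorname{colim}n_j$ and
$$e=\operatorname{colim}e_j\sqcup_{\operatorname{colim}\lambda pn_j}\lambda pn.$$
So $\mathcal D$ is bicomplete.

The projection $\mathcal D\to\mathcal E$ is a base change of $p$ followed by the cartesian fibration $(\mathcal C\downarrow u)\to\mathcal E$. Pull back the model structure of Lemma 5.2. It has the following properties.

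* The weak equivalences are the maps inverted by $w(n,e)=ue$.
* The cofibrations are the componentwise cofibrations.
* If $(n,e)$ is fibrant, then $e$ is fibrant and $pn\to ue$ is an equivalence. The latter holds because its map to the terminal object is cartesian in $(\mathcal C\downarrow u)$.

Define
$$L_1:M\to\mathcal D,\quad m\mapsto(0,Lm),\qquad\qquad L_2:N\to\mathcal D,\quad n\mapsto(n,\lambda pn).$$
Their right adjoints are $(n,e)\mapsto\pi e$ and $(n,e)\mapsto n$. Both $L_1$ and $L_2$ preserve cofibrations; for $L_2$, use $\pi\lambda\simeq0$. Both preserve and reflect weak equivalences, since $wL_1\simeq\gamma$ and $wL_2\simeq p$.

The images of their counits under $w$ are $uL\pi e\to ue$ and $pn\to ue$. These are equivalences at fibrant objects. So both adjunctions are comparisons, and Lemma 5.1 gives left Quillen equivalences
$$M\longleftarrow P_1\longrightarrow N_{\mathcal D}\longleftarrow P_2\longrightarrow N.$$
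By the natural equivalences in that lemma, their derived functors commute with the functors to $\mathcal C$ induced by $\gamma$, $wq$ and $p$.

Finally, given an equivalence $M'_\infty\simeq\mathcal C$, apply the same construction to $M'$, using the same $N$. Concatenating the two zigzags induces the given equivalence. ∎
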